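\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem*{oprob}{Open Problem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title[Non-free dualizing modules]{Duality groups with non-free dualizing module and solenoidal cycles in aspherical complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dualizing module of a Bieri--Eckmann duality group is torsion-free, and an old question asks whether it must be free abelian. We give counterexamples in every dimension $n\ge3$. They have finite classifying spaces, their dualizing modules contain $\Z[1/2]$, and for $n=3$ the group can be taken hyperbolic. In particular, the homology at infinity of a hyperbolic group need not be semistable. The construction adapts a device of Petrache from multi-marginal optimal transport: an infinite chain along which the weights of a cycle are forced to decay geometrically. We leave the question open for $n=2$. In that dimension a similar chain gives a finite aspherical $2$-complex whose universal cover carries a nonzero summable $2$-cycle, which answers a question of Gersten.
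\end{abstract}
\maketitle
\tableofcontents

\section{Introduction, definitions and setting}

Let $G$ be the fundamental group of a finite aspherical complex $X$, so that $H^*(G;\Z G)$ is the compactly supported cohomology $H^*_c(\widetilde X)$ of the universal cover. Following Bieri and Eckmann \cite{BE}, $G$ is a \emph{duality group of dimension $n$} if there is a $G$-module $D$, the \emph{dualizing module}, with natural isomorphisms $H^k(G;M)\cong H_{n-k}(G;D\otimes M)$ for all $k$ and all $G$-modules $M$. By \cite[Theorem VIII.10.1]{Br}, this holds if and only if
\begin{equation}\label{duality}
H^k(G;\Z G)=0\ \text{ for }k\neq n,\qquad H^n(G;\Z G)\ \text{ is torsion-free},
\end{equation}
and then $D=H^n(G;\Z G)$.

\medskip

Our main concern is whether $D$ must be a \emph{free} abelian group. The question goes back to the beginnings of the theory (see \cite[\S9]{Bi}, \cite[\S VIII.10]{Br}, and \cite{WW} for a recent discussion). The answer is positive for arithmetic groups \cite{BS} and mapping class groups \cite{Ha}, where $D$ is the homology of a wedge of spheres. It is also positive for right-angled Artin groups \cite{JM} and for finite-index subgroups of Coxeter groups \cite{Da1}, where $H^*(G;\Z G)$ is a direct sum of finitely generated groups.

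\medskip

The question has a meaning at infinity. Geoghegan and Mihalik \cite{GM} showed that $H^k(G;\Z G)$ is free modulo torsion exactly when the inverse system of groups $H_{k-1}(\widetilde X\setminus C)$, with $C$ compact, is \emph{semistable}, that is, satisfies the Mittag-Leffler condition. For $k=2$ this leads to the well-known problem of whether $H^2(G;\Z G)$ is free for all finitely presented groups, surveyed in \cite{Mih}. For $k=3$, Bestvina and Mess \cite{BM} found examples with torsion, but by \eqref{duality} these are not duality groups. To our knowledge, no published example has a non-free dualizing module.

\medskip

The idea we use comes from optimal transport. To show that cyclical monotonicity does not imply optimality for three marginals, Petrache \cite{Pe} builds an infinite chain of triples on which the balance equations force the recursion $b_{k+1}=b_k/4$. The chain carries no finite cycle, but it carries an infinite one with geometrically decaying weights, which he calls \emph{solenoidal}. We impose the same kind of recursion on a chain of $2$-cells. A cycle whose weights halve at each step cannot be integral, and dually one obtains a cohomology class divisible by every power of $2$. In Section \ref{sec:cex} we place this chain in a classifying space in such a way that \eqref{duality} holds. In Section \ref{sec:two} we use the summability of the weights instead, to answer Gersten's question on reduced $\ell^1$-homology.

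\section{The counterexample}\label{sec:cex}

We look for a group $G$ such that
\begin{equation}\label{cex}
\left\{\begin{array}{l}
G\text{ has a finite $3$-dimensional classifying space},\\
G\text{ is a duality group of dimension }3,\\
\text{its dualizing module contains }\Z[1/2].
\end{array}\right.
\end{equation}
Such a module is not free, since no nonzero element of a free abelian group is divisible by all powers of $2$.

\subsection{A halving chain of $2$-cells}
Take circles $x_k$, $k\in\Z$. For each $k$ attach a cylinder $f_k$, by a double covering onto $x_k$ at one end and by a homeomorphism onto $x_{k+1}$ at the other. Call the resulting telescope $T$. It has a shift $\tau$ with compact quotient, and a proper height function $h:T\to\R$ with $h(x_k)=k$ and $h\circ\tau=h+1$. Since
\begin{equation}\label{halving}
\partial f_k=x_{k+1}-2x_k,
\end{equation}
a sum $\sum b_kf_k$ is closed exactly when $b_{k+1}=b_k/2$.

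\begin{lemma}\label{lem:T}
The map $h^*:H^k_c(\R)\to H^k_c(T)$ is an isomorphism for $k\ne2$, and $H^2_c(T)\cong\Z[1/2]$. For each $x\in T$, the local homology $H_*(T,T\setminus x)$ is nonzero, free, and concentrated in degree $2$.
\end{lemma}
\begin{proof}
Give $T$ one vertex on each circle and one vertical edge in each cylinder. Then $C^*_c(T)$ is the direct sum of $h^*C_c^*(\R)$ and the complex $\delta x_k^*=f_{k-1}^*-2f_k^*$. This last differential is injective on finite sums, and $f_k^*\mapsto2^{-k}$ identifies its cokernel with $\Z[1/2]$. Near any point, $T$ is a plane or the product of a line and a tripod, which gives the last claim.
\end{proof}

\subsection{A simple construction from a right-angled Artin group}

\begin{prop}\label{prop:artin}
There is a group $G$ satisfying \eqref{cex} whose dualizing module is isomorphic, as an abelian group, to $\bigoplus_{\mathbb N}\Z\oplus\bigoplus_{\mathbb N}\Z[1/2]$.
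\end{prop}

\begin{rmk}\hfill
\begin{itemize}
\item \textit{(Higher dimensions)} By the K\"unneth formula, $G\times\Z^{n-3}$ is a duality group of dimension $n$, and its dualizing module has the same underlying group. This gives counterexamples for all $n\ge3$.
\item \textit{(Semistability)} By \cite{GM}, the second homology at infinity of a group satisfying \eqref{cex} is not semistable.
\item \textit{(Earlier tools)} Our group is a graph-wreath product in the sense of \cite{KM}. The splitting in the proof is modelled on the formula of Jensen and Meier \cite{JM} for finitely generated right-angled Artin groups.
\end{itemize}
\end{rmk}

\begin{proof}[Proof of Proposition \ref{prop:artin}]\hfill

\step{The group.} Triangulate $T/\tau$, subdivide barycentrically, and lift. Then $T$ is a flag complex, the vertices of its simplices are ordered $\tau$-invariantly, and $\langle\tau\rangle$ acts freely on the simplices with finitely many orbits. Define
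\[
A:=\langle\, a_v,\ v\text{ a vertex of }T\mid [a_u,a_v]=1\text{ for each edge }[u,v]\,\rangle,\qquad G:=A\rtimes\langle t\rangle,
\]
where $ta_vt^{-1}=a_{\tau v}$. The group $G$ is finitely presented. For a simplex $\sigma$, possibly empty, let $A_\sigma$ be the free abelian subgroup generated by the $a_v$ with $v\in\sigma$, and put
\[
q_\sigma:=\prod_{v\in\sigma}(a_v-1),\qquad p_\sigma:=\prod_{v\in\sigma}(a_v^{-1}-1).
\]

\step{A finite free resolution.} The Salvetti complex of a flag complex is aspherical (see \cite{BB}; the infinite case follows by taking unions). Hence $\Z$ has a free $\Z A$-resolution $P$ whose basis in degree $k$ consists of the simplices with $k$ vertices, including the empty simplex in degree $0$, with
\[
\partial[v_0,\dots,v_j]=\sum_i(-1)^i(a_{v_i}-1)[v_0,\dots,\widehat{v_i},\dots,v_j].
\]
As $\tau$ fixes the empty simplex, $P$ is not free over $\Z G$. We therefore replace the empty simplex by a line.

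Give $\R$ the vertex set $\Z$, and let $h_\#:C_*(T)\to C_*(\R)$ be the unique chain map sending each vertex $v$ to $\lfloor h(v)\rfloor$. It is induced by an equivariant cellular map properly homotopic to $h$. Put
\[
F_k:=\Z A\otimes\big(C_k(\R)\oplus C_{k-1}(T)\big),\qquad 0\le k\le3,
\]
where $C_{-1}(T)=0$. Let $\partial$ be $\Z A$-linear, equal to the usual boundary on $C_*(\R)$ and to that of $P$ on triangles, with
\[
\partial[v]=q_v\,h_\#[v],\qquad
\partial[u,v]=(a_u-1)[v]-(a_v-1)[u]-q_{[u,v]}\,h_\#[u,v].
\]
Then $\partial^2=0$, because $h_\#$ is a chain map and the generators belonging to a simplex commute. Sending the vertices of $\R$ to the empty simplex and its edges to $0$ gives a surjective chain map $F\to P$ with acyclic kernel. Thus $F$ resolves $\Z$.

The rule $t(r\otimes c)=trt^{-1}\otimes\tau c$ makes $F$ a complex of finitely generated free $\Z G$-modules. By \cite[Theorem VIII.7.1]{Br}, $G$ has a finite $3$-dimensional classifying space.

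\step{The cochain complex.} By \cite[Lemma VIII.7.4]{Br}, $\operatorname{Hom}_G(F,\Z G)$ is the complex of finitely supported cochains
\[
C^k=\Z A\otimes\big(C^k_c(\R)\oplus C^{k-1}_c(T)\big).
\]
Transposing $\partial$ gives, for $r\in\Z A$, a simplex $\sigma$ of $T$ and a cell $c$ of $\R$,
\begin{align}
\delta(r\otimes\sigma^*)&=\sum_{v\in\operatorname{lk}\sigma}[\sigma\cup v:\sigma]\;rp_v\otimes(\sigma\cup v)^*,\label{d1}\\
\delta(r\otimes c^*)&=r\otimes\delta c^*+(-1)^{\dim c}\sum_\sigma\langle c^*,h_\#\sigma\rangle\;rp_\sigma\otimes\sigma^*,\label{d2}
\end{align}
where $[\sigma\cup v:\sigma]=\pm1$ is the incidence number.

\step{A basis adapted to each simplex.} For a simplex $\rho$, possibly empty, let $A^\rho$ be the set of elements of $A$ in which each $a_v$, $v\in\rho$, has exponent sum zero. We claim that, for every simplex $\sigma$,
\begin{equation}\label{basis}
\{\,w\,p_{\sigma\setminus\rho}:\ \rho\subset\sigma,\ w\in A^\rho\,\}\quad\text{is a $\Z$-basis of }\Z A.
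\end{equation}
Indeed, $\Z[a^{\pm1}]$ has a basis consisting of $1$ and the elements $a^m(a^{-1}-1)$, $m\in\Z$. Taking tensor products, $\Z A_\sigma$ has the basis $\{a\,p_{\sigma\setminus\rho}:\rho\subset\sigma,\ a\in A_{\sigma\setminus\rho}\}$. Multiplication gives bijections $A^\sigma\times A_\sigma\to A$ and $A^\sigma\times A_{\sigma\setminus\rho}\to A^\rho$, and \eqref{basis} follows.

\step{The cohomology.} For $w\in A^\rho$, let $C(\rho,w)$ be spanned by the cochains $wp_{\sigma\setminus\rho}\otimes\sigma^*$ for the nonempty simplices $\sigma\supset\rho$, together with all $w\otimes c^*$ if $\rho=\emptyset$. By \eqref{d1} and \eqref{d2} this is a subcomplex, and by \eqref{basis}
\[
C^*=\bigoplus_\rho\bigoplus_{w\in A^\rho}C(\rho,w).
\]
If $\rho\ne\emptyset$, then $C(\rho,w)$ is the complex of cochains on the simplices containing $\rho$, shifted up by one degree. It computes $H^{*-1}(T,T\setminus x)$ for $x$ interior to $\rho$. By Lemma \ref{lem:T}, this is nonzero, free, and concentrated in degree $3$.

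If $\rho=\emptyset$, there is an exact sequence
\[
0\to C^{*-1}_c(T)\to C(\emptyset,w)\to C_c^*(\R)\to0,
\]
whose connecting map is $\pm h^*$ by \eqref{d2}. By Lemma \ref{lem:T}, the cohomology of $C(\emptyset,w)$ is $\Z[1/2]$ in degree $3$ and zero otherwise.

Each kind of summand occurs countably infinitely often. So \eqref{duality} holds with $n=3$, and $D$ is as stated.
\end{proof}

\subsection{A hyperbolic counterexample}
The preceding group contains many copies of $\Z^3$. They are not responsible for the phenomenon.

\begin{prop}\label{prop:hyp}
There is a hyperbolic group $G$ satisfying \eqref{cex}.
\end{prop}

\begin{rmk}\hfill
\begin{itemize}
\item \textit{(The boundary)} By \cite{BM} we have $D\cong\check H^2(\partial G;\Z)$. So the \v Cech cohomology of the boundary of a hyperbolic group can be torsion-free without being free.
\item \textit{(Earlier tools)} We use Davis's reflection construction \cite{Da2}, the method of \cite{Da1,DDJO} for computing its cohomology, and a subdivision due to Dranishnikov \cite{Dr}. A flag complex is \emph{flag-no-square} if it has no induced $4$-cycle. Gromov's criterion says that a group is hyperbolic if it acts properly and cocompactly on a simply connected cube complex with flag-no-square vertex links (see \cite[Appendix I.6]{Da2}).
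\end{itemize}
\end{rmk}

\begin{proof}[Proof of Proposition \ref{prop:hyp}]\hfill

\step{Thickening the chain.} Triangulate $M:=T\times[0,1]$ in a $\tau$-invariant way, so that each annulus $x_k\times[0,1]$ is a full subcomplex. Call the simplices of $M$ \emph{coarse}. The \emph{carrier} of a point is the smallest coarse simplex containing it.

Let $L$ be the following subdivision of the $2$-skeleton of $M$. Add the midpoint $m_e$ of each edge $e$. In each triangle $f$, add one interior vertex $i_{a,f}$ for each corner $a$. Join $i_{a,f}$ to $a$, to the midpoints of the two sides of $f$ at $a$, and to the other two interior vertices of $f$. This cuts $f$ into ten triangles, and $L$ is flag-no-square \cite{Dr}. By inspection,
\begin{equation}\label{nested}
\text{the carriers of the vertices of any simplex of $L$ are nested.}
\end{equation}
In particular, coarse subcomplexes give full subcomplexes of $L$. Also, no edge of $L$ joins two different annuli, so the vertices of a simplex lie in distinct $\tau$-orbits.

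Since $M$ is properly homotopy equivalent to $T$, Lemma \ref{lem:T} and the exact sequence of $(M,L)$ show that $h^*:H_c^k(\R)\to H^k_c(L)$ is an isomorphism for $k\le1$. They also give an exact sequence $0\to\Z[1/2]\to H^2_c(L)\to C_c^3(M)\to0$. Hence
\begin{equation}\label{H2L}
H^2_c(L)\cong\Z[1/2]\oplus(\text{a free abelian group}).
\end{equation}

\step{The group.} Let $W$ be the right-angled Coxeter group with nerve $L$, generated by the vertex set $S$ of $L$. Let $\Gamma:=W\rtimes\langle t\rangle$, with $t$ acting by $\tau$. Let $G$ be the kernel of the map $\Gamma\to(\Z/2)^{S/\tau}$ that sends each $s\in S$ to its orbit and $t$ to $0$. It has finite index in $\Gamma$.

\step{The group is hyperbolic.} Let $B$, $C_0$, $C_1$ be the parts of $L$ at heights $[0,1]$, $0$, $1$, and let $N$ be obtained from $B$ by coning off $C_0$ and $C_1$ separately. As these subcomplexes are full, $N$ is flag.

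An induced $4$-cycle of $N$ would contain a cone point. It cannot contain both, since $C_0\cap C_1=\emptyset$. So some vertex $b\notin C_j$ of $B$ would have two non-adjacent neighbours in $C_j$. But the annuli are full in $M$. Hence a coarse vertex $b\notin C_j$ has no neighbour in $C_j$, a midpoint has at most one, and $b=i_{a,f}$ has at most $a$ and one midpoint adjacent to $a$. Thus $N$ is flag-no-square.

Now $\Gamma$ is the HNN extension of $W_B$ along $\tau:W_{C_0}\to W_{C_1}$. Form the associated tree of spaces, in which copies of the Davis cube complex $\Sigma_B$ are joined by copies of $\Sigma_{C_0}\times[0,1]$. This cube complex is simply connected, all its vertex links are $N$, and $\Gamma$ acts simply transitively on its vertices. By Gromov's criterion $\Gamma$ is hyperbolic, and so is $G$.

\step{A classifying space.} Let $L'$ be the barycentric subdivision of $L$. Let $K\supset L$ be the mapping cylinder of an equivariant cellular approximation $L'\to\R$ of $h$. For a simplex $c=(\sigma_0\subset\dots\subset\sigma_j)$ of $L'$ put $S(c):=\sigma_0$, and put $S(c):=\emptyset$ for the other cells of $K$. Define
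\[
U:=(W\times K)/\sim,
\]
where $(w,x)\sim(w',x)$ if $x$ is interior to a cell $c$ and $w^{-1}w'\in W_{S(c)}$.

Being contractible, $K$ is homotopy equivalent relative to $L$ to the cone on $L$. So $U$ is homotopy equivalent to the Davis complex of $W$, which is contractible \cite{Da2}. The group $\Gamma$ acts cocompactly on $U$. Its cell stabilizers are conjugates of the finite groups $W_{S(c)}$, which inject into $(\Z/2)^{S/\tau}$. Hence $U/G$ is a finite $3$-dimensional classifying space, and $H^*(G;\Z G)=H^*_c(U)$.

\step{Splitting the cochains.} The finitely supported cochains on the cells of $U$ over a cell $c$ of $K$ are the right $W_{S(c)}$-invariant elements of $\Z W$. The coboundary is given by the incidence numbers of $K$ and the inclusions between these subgroups.

For $w\in W$, the set $\rho(w):=\{s\in S:|ws|<|w|\}$ is a simplex or is empty. Let $b_w$ be the sum of the elements of the coset $wW_{\rho(w)}$, in which $w$ is the unique longest element. For a simplex $\sigma$, the longest elements of the cosets of $W_\sigma$ are exactly the $w$ with $\sigma\subset\rho(w)$. By triangularity with respect to length, the corresponding $b_w$ form a basis of the $W_\sigma$-invariants. Therefore
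\begin{equation}\label{split}
H^*_c(U)\cong\bigoplus_{w\in W}H_c^*(K,Y_{\rho(w)}),
\end{equation}
where $Y_\rho\subset L'$ is the subcomplex of the cells $c$ with $S(c)\not\subset\rho$.

We have $Y_\emptyset=L$, and $K$ properly deformation retracts to $\R$. So the summand for $w=1$ is concentrated in degree $3$, where it equals $H^2_c(L)$. By \eqref{H2L}, it is torsion-free and contains $\Z[1/2]$.

\step{The other summands.} Let $\rho\ne\emptyset$. Then $Y_\rho$ is a deformation retract of $L\setminus\rho$. By \eqref{nested}, $\rho$ has a vertex $x$ with smallest carrier $\kappa$. The simplex $\rho$ lies in the open coarse star of $\kappa$ and is star-shaped about $x$. So radial projection from $x$ deformation retracts both $L\setminus\rho$ and $L\setminus x$ onto the complement of that star. It follows that $H_*(L,Y_\rho)$ is computed by the chain complex on the coarse simplices of dimension at most $2$ that contain $\kappa$.

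If we include the $3$-simplices containing $\kappa$, we obtain $H_*(M,M\setminus x)$. This vanishes in degrees at most $2$, by Lemma \ref{lem:T} and the K\"unneth formula. Thus $H_*(L,Y_\rho)$ is free and concentrated in degree $2$, and it is generated by boundaries of coarse $3$-simplices. These are finite cycles of $L$, so $H_2(L)\to H_2(L,Y_\rho)$ has a section. Evaluation on this section shows that $H^2(L,Y_\rho)\to H^2_c(L)$ is split injective.

The exact sequence of the triple $(K,L,Y_\rho)$ now shows that $H^*_c(K,Y_\rho)$ is concentrated in degree $3$, where it is the cokernel of this split injection. It is therefore a direct summand of $H^2_c(L)$, and is torsion-free. With \eqref{split}, this proves \eqref{duality} and \eqref{cex}.
\end{proof}

\section{Solenoidal cycles in dimension two}\label{sec:two}

\subsection{A special property of degree two}
In the proof of Proposition \ref{prop:artin}, the element $t$ preserves $C(\emptyset,1)$ and acts on its cohomology $\Z[1/2]$ by $2^{\pm1}$. Divisibility cannot arise in this way one degree lower.

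\begin{lemma}
Let $G$ be finitely generated and one-ended, and let $g\in G$ have infinite order. If $\xi\in H^2(G;\Z G)$ satisfies $\xi g=2\xi$, then $\xi=0$.
\end{lemma}
\begin{proof}
The kernel of $g-2$ on $H^2(G;\Z G)$ is a quotient of $H^1(G;I)$, where $I=\Z G/\Z G(g-2)$. Let $\widehat I$ be the coinduced module of functions $u:G\to\Z[1/2]$ with $u(gx)=2u(x)$. Then $I$ consists of the functions supported on finitely many cosets $\langle g\rangle x$. By Shapiro's lemma, $H^1(G;\widehat I)=H^1(\langle g\rangle;\Z[1/2])=0$. It is thus enough to show that $(\widehat I/I)^G=0$.

If $u$ is invariant modulo $I$, it changes value along only finitely many $\langle g\rangle$-orbits of edges of the Cayley graph. So it takes finitely many nonzero values up to powers of $2$, and each level set $\{u=c\}$ with $c\neq0$ has finite edge boundary. Such a set is disjoint from its $g$-translate, so it is finite by one-endedness. Hence $u\in I$.
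\end{proof}

\subsection{A summable cycle in a contractible $2$-complex}
For a finite aspherical complex $X$ with fundamental group $G$, the \emph{reduced $\ell^1$-homology} $\overline H{}^{(1)}_k(G)$ is the space of summable real $k$-cycles of $\widetilde X$ modulo the closure of the finite ones. Allcock and Gersten \cite{AG} showed that it always vanishes for $k=1$. Gersten asked whether it vanishes in all positive degrees, and Mineyev \cite{Min} proved that it does for combable groups. A solenoidal cycle shows that the general answer is negative.

\begin{prop}\label{prop:l1}
There is a finite aspherical $2$-complex $X$ whose universal cover carries a nonzero summable $2$-cycle. Since $\widetilde X$ has no nonzero finite $2$-cycle, $\overline H{}^{(1)}_2(\pi_1X)\ne0$.
\end{prop}

\begin{rmk}
The proof is a small explicit embedding in the spirit of Sapir \cite{Sa}. It relies on the following two results.
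\begin{itemize}
\item \textit{(Gruber \cite{Gru})} Let $\Theta$ be a connected graph with an immersion into a finite rose, regarded as a labelling. A \emph{piece} is a labelled path having two distinct label-preserving maps to $\Theta$. If no homotopically nontrivial closed path is a concatenation of fewer than six pieces, then the mapping cone of the immersion is aspherical.
\item \textit{(Dicks--Leary \cite{DL})} In the right-angled Artin group of a cycle $\alpha_0,\alpha_1,\dots,\alpha_\ell=\alpha_0$ with $\ell\ge4$, the elements $b_i=\alpha_{i-1}^{-1}\alpha_i$ generate a subgroup with presentation $\langle b_1,\dots,b_\ell\mid b_1^k\cdots b_\ell^k,\ k\in\Z\rangle$.
\end{itemize}
\end{rmk}

\begin{proof}[Proof of Proposition \ref{prop:l1}]\hfill

\step{The chain.} Take the two-sided telescope of the free group automorphism $x\mapsto xy$, $y\mapsto x$. It has loops $x_k,y_k$ and $2$-cells $P_k,Q_k$, with
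\[
\partial P_k=x_{k+1}-x_k-y_k,\qquad\partial Q_k=y_{k+1}-x_k .
\]
It deformation retracts to $x_0\vee y_0$, so attaching discs $D_x,D_y$ along $x_0,y_0$ gives a contractible complex $Y$. With $\lambda=(1+\sqrt5)/2$, set
\begin{equation}\label{zm}
z_m:=\lambda D_x+D_y+\sum_{0\le k<m}\lambda^{-k-1}(\lambda P_k+Q_k).
\end{equation}
Since $\lambda^2=\lambda+1$, we have $\partial z_m=\lambda^{-m}(\lambda x_m+y_m)$.

Subdivide the quotient of the telescope by its shift into a simplicial complex, and then cut each edge into four. The $1$-skeleton $\Lambda$ has girth at least $12$, and each $2$-cell $f$ is bounded by an induced $12$-cycle. Index the lifts $e_k$ of each edge $e$ and $f_k$ of each $2$-cell $f$ so that the shift raises $k$ by one. We can arrange that the chains $z_m$ involve $f_k$ only for $k\ge0$. The coefficient of $f_k$ in $z_m$ is $O(\lambda^{-k})$.

\step{An infinite aspherical presentation.} Take letters $S=\{a_e,s_e\}$, two for each edge of $\Lambda$. Subdivide $e_k$ and label it by the word $a_e^ks_e$. This turns the $1$-skeleton of $Y$ into a graph $\Theta$ immersed in the rose on $S$. Let $W_{f,k},W_x,W_y$ be the words read around $f_k,D_x,D_y$, with the base points of the $f_k$ chosen equivariantly among the original vertices.

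Suppose a reduced path crosses an entire edge $e_k$ and continues on both sides. Its label then determines $e_k$, and hence the path. So a reduced piece lies in at most two of the edges $e_k$. Five such pieces lie in at most ten, which form a forest. Gruber's theorem therefore applies. As $Y$ is contractible, the mapping cone is homotopy equivalent to the presentation complex of
\begin{equation}\label{H}
H:=\langle S\mid W_x,\ W_y,\ W_{f,k}\ \text{ for all $f$ and all }k\in\Z\rangle,
\end{equation}
which is thus aspherical.

\step{The subgroups $H_f$.} Let $S_f$ consist of the letters of the edges of $f$. We claim that $H_f:=\langle S_f\mid W_{f,k},\ k\in\Z\rangle$ embeds in $H$.

Shifting the indexing of the $e_k$, or reversing $e$, amounts to a change of basis in the free group on $a_e,s_e$. So we may index the lifted vertices as $(v,k)$ in such a way that the $i$-th edge of $f_k$ runs from $(v_{i-1},k)$ to $(v_i,k)$ and has label $a_i^ks_i$. Put $r_i=s_1\cdots s_i$ and $b_i=r_{i-1}a_ir_{i-1}^{-1}$. Then $W_{f,k}=b_1^k\cdots b_{12}^k\,r_{12}$, so
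\[
H_f=\langle b_1,\dots,b_{12}\mid b_1^k\cdots b_{12}^k,\ k\in\Z\rangle*\langle r_1,\dots,r_{11}\rangle,
\]
where the second factor is free.

Consider the free product of the right-angled Artin group of $\Lambda$, with generators $\alpha_v$, and the free group on letters $\beta_v$. If $e_0$ runs from $(u,m)$ to $(v,n)$, set
\[
\theta(a_e)=\beta_u^{-1}\alpha_u^{-1}\alpha_v\beta_u,\qquad\theta(s_e)=\beta_u^{-1}\alpha_u^{-m}\alpha_v^n\beta_v .
\]
Then $\theta(a_e^ks_e)=(\alpha_u^{m+k}\beta_u)^{-1}(\alpha_v^{n+k}\beta_v)$. So $\theta$ kills the label of every closed path and is defined on $H$. After conjugation by $\beta_{v_0}$, it sends $b_i$ to $\alpha_{v_{i-1}}^{-1}\alpha_{v_i}$ and $r_i$ to $\beta_{v_i}\beta_{v_0}^{-1}$. The cycle bounding $f$ is induced, so by \cite{DL} the two factors of $H_f$ embed in the two factors of the target. This proves the claim.

\step{The complex $X$.} The automorphism $\varphi$ given by $a_e\mapsto a_e$, $s_e\mapsto a_es_e$ sends $W_{f,k}$ to $W_{f,k+1}$. So it induces an automorphism of each $H_f$. The corresponding multiple HNN extension of $H$ has the finite presentation
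\[
G=\langle S,\ t_f\mid W_x,\ W_y,\ W_{f,0},\ \ t_fut_f^{-1}\varphi(u)^{-1}\ \text{ for all $f$ and }u\in S_f\rangle .
\]
Let $X$ be its presentation complex. For a word $w$, write $[w]$ for the $1$-chain of the path that reads $w$ from the identity in $\widetilde X$.

Let $B_f$ be the linear map sending an edge labelled $u\in S_f$ to the lift of the cell $t_fut_f^{-1}\varphi(u)^{-1}$ in which that edge lies between the two $t_f$-edges. It is equivariant and preserves $\ell^1$-norms. The coefficient in $\partial B_f\gamma$ of the $t_f$-edge ending at a vertex $g$ is $-(\partial\gamma)(g)$, and
\begin{equation}\label{band}
\partial B_f\big(t_f[W_{f,k}]\big)=t_f[W_{f,k}]-[W_{f,k+1}].
\end{equation}

\step{The complex $X$ is aspherical.} Let $c$ be a finite $2$-cycle of $\widetilde X$. Write it as $\sum_fB_f\gamma_f$ plus a combination of the cells of $W_{f,0},W_x,W_y$, with coefficients $\mu_f,\mu_x,\mu_y\in\Z G$.

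The $t_f$-edges show that $\partial\gamma_f=0$. The edges labelled by $S_f$ form disjoint copies of the Cayley graph of $H_f$. Hence $\gamma_f$ is a finite sum $\sum_k\nu_{f,k}t_f[W_{f,k}]$ with $\nu_{f,k}\in\Z G$.

Since \eqref{H} is aspherical, the chains $[W_{f,k}],[W_x],[W_y]$ are linearly independent over $\Z H$, and therefore over $\Z G$. So $\partial c=0$ and \eqref{band} give $\mu_x=\mu_y=0$, together with
\[
\nu_{f,k}t_f=\nu_{f,k-1}\quad(k\neq0),\qquad\nu_{f,0}t_f+\mu_f=\nu_{f,-1}.
\]
Only finitely many $\nu_{f,k}$ are nonzero, so all of them vanish, and then $\mu_f=0$. Thus $c=0$, and $\widetilde X$ is contractible.

\step{The summable cycle.} Let $E_{f,0}$ be the cell of $W_{f,0}$ based at the identity, and define
\[
E_{f,k+1}:=t_fE_{f,k}-B_f\big(t_f[W_{f,k}]\big),\qquad k\ge0.
\]
By \eqref{band}, $\partial E_{f,k}=[W_{f,k}]$. Since $W_{f,k}$ has length $O(1+k)$, we have $\|E_{f,k}\|_1=O(1+k^2)$.

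The labelling lifts to a map $j:\Theta\to\widetilde X$. Send $f_k$ to the translate of $E_{f,k}$ that fills $j(\partial f_k)$, and send $D_x,D_y$ to the corresponding cells of $W_x,W_y$. This defines a linear map $J$ with $\partial J=j_\#\partial$.

As $\sum k^2\lambda^{-k}<\infty$, the chains $Jz_m$ converge in $\ell^1$. Their boundaries have norm $O(m\lambda^{-m})$, so the limit is a cycle. No $E_{f,k}$ involves a cell of $W_x$, so by \eqref{zm} the limit has coefficient $\lambda\ne0$ on the cell $JD_x$.
\end{proof}

Proposition \ref{prop:l1} does not produce a divisible class in $H^2(G;\Z G)$. Duality groups of dimension $1$ are free groups, whose dualizing modules are free abelian. After Section \ref{sec:cex}, one dimension therefore remains.

\begin{oprob}
Is the dualizing module of every $2$-dimensional duality group free abelian?
\end{oprob}

\end{document}
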